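\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ep}{\epsilon}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Non-vanishing of theta lifts in all ranks]{Local-global non-vanishing of theta lifts\\ for symplectic-orthogonal dual pairs\\ in all ranks over global fields}
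\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the non-vanishing of the global theta lift of a cuspidal representation, for symplectic-orthogonal dual pairs of all sizes over any global field of characteristic not $2$. The local components are arbitrary, and the lift need not be cuspidal. It follows that once a representation lifts to one space, the only obstructions to lifting it to another space of the same character and no smaller dimension are local. For $\Sp(2\ell)$ over a number field, we show that no $L$-function condition is needed above dimension $3\ell$, and that this bound is sharp for even $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a global field of characteristic not $2$. Let $W$ and $V$ be spaces over $F$ of dimensions $n\geq1$ and $m$, one symplectic and the other quadratic. Let $G$ and $H$ be their isometry groups, with the metaplectic cover understood when the quadratic space has odd dimension. We exclude $G=\OO(1,1)$. Put $\ep=1$ if $W$ is symplectic and $\ep=-1$ otherwise, and set
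\[
 d=n+\ep,\qquad s_V=\tfrac12(m-d).
\]
This paper determines when a cuspidal representation of $G(\A)$ has a non-zero theta lift to $H(\A)$.

\begin{thm}\label{T:main1}
Let $\pi$ be an irreducible cuspidal automorphic representation of $G(\A)$, and let $\chi$ be the character of $V$. The global theta lift $\Theta_V(\pi)$ is non-zero if and only if $\pi_v$ has a non-zero theta lift to $V_v$ at every place $v$ and one of the following holds.
\begin{enumerate}[(a)]
\item $L(s,\pi,\chi)$ has a pole at some $s\geq1$ in $\frac12-s_V+\Z_{\geq0}$.
\item $s_V\geq0$, and $L(s,\pi,\chi)$ has no zero at $s=\frac12+s_V$.
\end{enumerate}
\end{thm}

Here $L(s,\pi,\chi)$ is the complete standard $L$-function of the doubling method. In positive characteristic, its bad factors are normalized by the poles of the local zeta integrals; see \eqref{E:ord}.

Let us describe the earlier results, which all concern number fields. Extending work of Roberts \cite{Ro}, Takeda \cite[Theorem 1.1]{T} obtained a sufficient condition when $m=d+1$ and the Langlands exponents of every $\pi_v$ are less than $1$. After the works \cite{KR3,Mo,GJS,GT}, the best published criteria are those of Yamana \cite{Y} and Gan, Qiu and Takeda \cite[Theorem 1.3]{GQT}. They assume that all the lower lifts in the Witt tower vanish, so that $\Theta_V(\pi)$ is cuspidal. Moreover, for $\ep=1$ and $m>d+1$, the theorem of \cite{GQT} may require changing $V$ at the real places.

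The two main new features of Theorem \ref{T:main1} are that it applies beyond the first occurrence, and that it holds over function fields, where the Siegel-Weil formula was available in the convergent range \cite{X}. The first feature does not follow formally from the tower property, since a criterion at the first occurrence gives no information on the $L$-values at the later points. It allows us to compare different towers, because (a) and (b) depend only on $m$ and $\chi$.

\begin{thm}\label{T:main2}
Let $m_\chi(\pi)$ be the least dimension of a space of character $\chi$ to which $\pi$ has a non-zero global theta lift. If $V$ has character $\chi$ and $\dim V\geq m_\chi(\pi)$, then $\Theta_V(\pi)\neq0$ if and only if every $\pi_v$ has a non-zero theta lift to $V_v$. Thus, in each tower of character $\chi$, the global first occurrence is the maximum of $m_\chi(\pi)$ and the local first occurrences.
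\end{thm}

For orthogonal $G$, the different towers correspond to the twists of $\pi$ by sign characters. The case $m=d+1$ gives Takeda's theorem over all our fields, with no bound on the exponents.

\begin{cor}\label{C:main}
Suppose $m=d+1$ and every $\pi_v$ has a non-zero theta lift to $V_v$. If the incomplete $L$-function $L^S(s,\pi,\chi)$ has no zero at $s=1$, then $\Theta_V(\pi)\neq0$. If it has a pole there, then $V=V'\oplus\HH$ with $\Theta_{V'}(\pi)\neq0$, where $\HH$ is the hyperbolic plane.
\end{cor}

As an application, we find a range in which the $L$-function can be dropped altogether. Part (1) below is the only result that uses Arthur's classification \cite{A}.

\begin{thm}\label{T:main3}
Let $F$ be a number field, $G=\Sp(2\ell)$, and $m$ even.
\begin{enumerate}[(1)]
\item If $m>3\ell$, then $\Theta_V(\pi)\neq0$ if and only if every $\pi_v$ has a non-zero theta lift to $V_v$.
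\item For $F=\Q$ and every even $\ell$, this equivalence fails for some $\pi$ and some $V$ with $m=3\ell$.
\end{enumerate}
\end{thm}

The key step is a Rallis inner product formula for square-integrable lifts which need not be cuspidal (Theorem \ref{T:inner}). We start on a group of very large rank, where the Siegel-Weil formula is easy, and recover the inner product as a limit at a cusp. The second term identity is not used. The idea of enlarging the group is due to M{\oe}glin \cite{Mo}. Descent by rank one constant terms appears in \cite{GT,GQT}, regularization by Hecke operators in \cite{Ic}, and Fourier-Jacobi coefficients of Eisenstein series in \cite{Ik1}. We also need the local statement conjectured in \cite[\S11]{GQT}, and include a proof. Unitary and quaternionic pairs are not considered.

The paper is organized as follows. Section 2 fixes notation. Sections 3 and 4 are local. Section 5 studies the regularized theta integral. In Section 6 we prove the inner product formula, Theorems \ref{T:main1} and \ref{T:main2}, and Corollary \ref{C:main}. Theorem \ref{T:main3} is proved in Section 7.

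\section{Notations and Preliminaries}

We fix a non-trivial additive character $\psi$ and write $[G]=G(F)\backslash G(\A)$.

If $\ep=-1$, a \emph{sign character} is $1$ or $\det$ locally, and a product of $\det_v$ over an even number of places globally. In this case a \emph{space} $V$ means a symplectic space together with a sign character $\eta$, and we twist the Weil representation by $\eta$. So $\Theta_V(\pi)$ is the usual lift of $\pi\otimes\eta$. If $\ep=1$, the only sign character is $1$. Two spaces are in the same \emph{tower} if they have the same $\eta$ and differ by hyperbolic planes. By the Hasse-Minkowski theorem, this can be checked locally.

Let $G_N$ be the isometry group of the split $2N$-dimensional space of the same type as $W$, or its metaplectic cover when necessary. Let $Q_k$ be the stabilizer of the standard isotropic $k$-plane $X_k$, with Levi factor $\GL(k)\times G_{N-k}$ and unipotent radical $U_k$. Let $Z_k\subset U_k$ be the subgroup acting trivially on $X_k^\perp$. Its characters $\psi_T$ are indexed by the forms $T$ on $F^k$ of the same type as $V$. Unless otherwise stated, $T$ is non-degenerate.

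The Weil representation $\omega_{V,N}$ of $G_N\times H$ on $\Sw(V^N)$ satisfies
\[
 \omega(\m(A),h)\phi(x)=\chi_V(\det A)|\det A|^{m/2}\phi(h^{-1}xA),\qquad A\in\GL(N).
\]
We call $\chi_V$ the character of $V$. It is trivial if $\ep=-1$. If $\ep=1$ it is the discriminant character, multiplied for odd $m$ by the genuine character attached to $\psi$. Hence it determines the parity of $m$.

Put $\rho_N=\frac12(N+\ep)$, and let $I_N(s,\chi)$ be the normalized induction of $\chi|\det|^s$ from $Q_N$. The functions $\Phi_\phi(g)=\omega(g)\phi(0)$ form a submodule
\[
 R_N(V)\subset I_N(\tfrac m2-\rho_N,\chi_V).
\]
Over a non-archimedean field, $R_N(V)$ is the space of $H$-coinvariants of $\omega_{V,N}$, by a theorem of Rallis \cite[Ch.~3, \S IV]{MVW}.

For a holomorphic global section $\Phi$, let $E_N(s,\Phi)$ be the Eisenstein series, which converges for $\operatorname{Re}s>\rho_N$. It is holomorphic at $s=0$, as is the standard intertwining operator $M(s)$. We have $M(0)^2=1$ and $E_N(s,\Phi)=E_N(-s,M(s)\Phi)$; see \cite{MW,KR2}. At archimedean places we use $K$-finite sections and Fock vectors, for maximal compact subgroups compatible with all our embeddings.

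The space $\Theta_V(\pi)$ is spanned by the functions
\[
 \theta(\phi,f)(h)=\int_{[G]}\theta(\phi)(g,h)\overline{f(g)}\,dg,\qquad\phi\in\omega_{V,W},\ f\in\pi.
\]
If it is non-zero, then so is $\Theta_{V\oplus\HH}(\pi)$. Indeed, by cuspidality, the former consists of constant terms of the latter \cite{Ra}. We say that $\pi_v$ \emph{lifts to} $V_v$ if it is a quotient of $\omega_{V_v,W_v}$. At archimedean places, the smooth and algebraic versions of this condition agree \cite{BS}. It holds at all $v$ if $\Theta_V(\pi)\neq0$.

Finally, we recall the doubling method \cite{PSR,LR,G}; see \cite{Ka} for positive characteristic. Identify $G_n$ with the group of $W\oplus(-W)$, so that $Q_n$ stabilizes the diagonal. Under $\iota:G\times G\to G_n$, the representation $\omega_{V,n}$ pulls back to $\omega_{V,W}\otimes\overline{\omega}_{V,W}$. For factorizable data unramified outside $S$,
\begin{align*}
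 \cZ(s,\Phi,f_1,f_2)&:=\int_{[G\times G]}E_n(s,\Phi)(\iota(g_1,g_2))\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2\\
 &=\frac{L^S(s+\frac12,\pi,\chi)}{b^S(s)}\prod_{v\in S}\cZ_v(s,\Phi_v,f_{1,v},f_{2,v}).
\end{align*}
We only consider points $s_0\geq0$ in $s_V+\Z$. There $b^S$ is an absolutely convergent abelian Euler product. Let $e_v\geq0$ be the maximal order of the pole of $\cZ_v$ at $s_0$. The corresponding Laurent coefficient $\cZ_v^*$ is a non-zero $G\times G$-invariant functional on $I_n(s_0,\chi_v)\otimes\overline\pi_v\otimes\pi_v$. For large $S$ we have
\begin{equation}\label{E:ord}
 \ord_{s_0+1/2}L(s,\pi,\chi)=\ord_{s_0+1/2}L^S(s,\pi,\chi)-\sum_{v\in S}e_v.
\end{equation}
Over number fields, this is Yamana's theorem that the standard local factors are the greatest common divisors of the zeta integrals \cite{Y}. Over function fields we take \eqref{E:ord} as the definition of the left side. The right side is non-increasing in $S$ and bounded below (Proposition \ref{P:descent}), so it stabilizes. In both cases, \eqref{E:ord} is the least order at $s_0$ of the global integrals $\cZ$.

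\section{Constituents of degenerate principal series}

In this section $F$ is a non-archimedean local field of characteristic not $2$. The results are known in characteristic $0$ (see \cite[\S5]{GQT}). We give proofs valid in general.

Let $\Pi$ be a smooth representation of $G_N$, and let $\dim T=k\leq N$. By the Stone-von Neumann theorem,
\[
 \Pi_{Z_k,\psi_T}=\omega_{T,N-k}\otimes J_T\Pi
\]
as representations of $G_{N-k}\ltimes U_k$, where $J_T\Pi$ is a representation of $G_{N-k}$. The functors $J_T$ are exact, and $J_{T\oplus T'}=J_{T'}J_T$. We call $T$ \emph{maximal} for $\Pi\neq0$ if its dimension is maximal subject to $J_T\Pi\neq0$; here $T=0$ is allowed. Then $Z_{N-k}$ acts trivially on $J_T\Pi$, since every non-trivial character of $Z_{N-k}$ is conjugate to some $\psi_{T'\oplus0}$ with $T'\neq0$.

\begin{lemma}\label{L:FJ}
\begin{enumerate}[(a)]
\item $J_TI_N(s,\chi)=I_{N-k}(s,\chi\chi_T^{-1})$.
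\item $J_TR_N(V)=R_{N-k}(V')$ if $V=T\oplus V'$, and $J_TR_N(V)=0$ if $T$ does not embed in $V$.
\item Let $Z_N\neq1$ and $s\in\R$. Then $I_N(s,\chi)$ has a constituent trivial on $Z_N$ only if $\chi=1$ and $s=\pm\rho_N$. In that case these constituents are the sign characters, each occurring once. For $s=\rho_N$ they are quotients.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Filter by the $Q_k$-orbits of Lagrangians $Y$. If $0\neq x\in Y\cap X_k$, then the elements $x\cdot y$ ($y\in X_k$) of $Z_k=S^2X_k$ or $\wedge^2X_k$ stabilize $Y$, and $\psi_T$ is non-trivial on them. So only the open orbit contributes. On it, induction inside the Heisenberg group gives $\omega_{T,N-k}$. This accounts for the factor $\chi_T|\det|^{k/2}$ of the inducing character, and $\rho_N-\frac k2=\rho_{N-k}$.

(b) The $\psi_T$-coinvariants of $\Sw(V^k)\otimes\omega_{V,N-k}$ are obtained by restricting to the $x\in V^k$ with Gram matrix $T$. This set is empty or, by Witt's theorem, equal to $H/H(V')$. Now take $H$-coinvariants.

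(c) The conjugates of $Z_N$ generate a subgroup containing the unipotent radicals of all parabolic subgroups. So such a constituent is a character of order at most $2$. Comparing cuspidal supports gives $\chi=1$ and $s=\pm\rho_N$, and shows that it is a sign character. The cuspidal support is regular for the identity component, which gives multiplicity one. The quotient maps are given by integration over $Q_N\backslash G_N$.
\end{proof}

\begin{lemma}\label{L:const}
Let $s=\rho_N-m'/2>0$ with $m'\in\Z$. The representations $R_N(V')$, for $V'$ of dimension $m'$ and character $\chi$, are irreducible and inequivalent, and each occurs once in $I_N(s,\chi)$. If $T$ is maximal for a constituent $\Pi$ of $I_N(s,\chi)$, and either $Z_{N-\dim T}\neq1$ or $T$ has dimension $m'$ and character $\chi$, then $\Pi$ is one of these $R_N(V')$, with underlying form $T$.
\end{lemma}
\begin{proof}
The representations $I_N(\pm s,\chi)$ have the same constituents. Let $T$, of dimension $k$, be maximal for a constituent $\Pi$. If $Z_{N-k}=1$, then $k\geq m'$. Otherwise Lemma \ref{L:FJ} gives $k=m'$ and $\chi_T=\chi$, and $J_T\Pi$ consists of sign characters.

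Hence every constituent of $R_N(V')$ has non-zero $J_{V'}$. But $J_{V'}R_N(V')$ is the sign character of $V'$, which is one-dimensional. So $R_N(V')$ is irreducible and determines $V'$. The other assertions hold because this character occurs exactly once in $J_{V'}I_N(s,\chi)=I_{N-m'}(\rho_{N-m'},1)$.
\end{proof}

\begin{prop}\label{P:quot}
Let $m\geq d$. Every constituent of $I_n(s_V,\chi)/R_n(V)$ is a quotient of some $R_n(V')$, where $V'$ has dimension $2d-m$ and character $\chi$, and is not in the tower of $V$.
\end{prop}
\begin{proof}
First let $s_V>0$, and let $T$, of dimension $k$, be maximal for a constituent $\Pi$ of the quotient.

If $Z_{n-k}=1$, then $J_TI_n(s_V,\chi)$ is irreducible. So $J_TR_n(V)=0$, and $T$ does not embed in $V$. This forces $\ep=1$, $k=n$ and $m=n+2$, and $V\oplus(-T)$ must have a four-dimensional anisotropic kernel. Thus $\chi_T=\chi$, the towers differ, and $\Pi=R_n(T)$.

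If $Z_{n-k}\neq1$, then $\Pi=R_n(V')$ by Lemma \ref{L:const}. Suppose that $V=V'\oplus\HH^{2s_V}$. After twisting we may assume $\eta=1$, and then
\[
 J_{V'}R_n(V)=R_{n-k}(\HH^{2s_V})\subset I_{n-k}(\rho_{n-k},1).
\]
In the model in which $G_{n-k}$ acts linearly, $\Phi_\phi(g)$ is the integral of $\phi(g^{-1}y)$ over a linear subspace. So this submodule contains a non-zero non-negative function, and hence has a trivial quotient. Then the trivial representation does not occur in $J_{V'}$ of $I_n(s_V,\chi)/R_n(V)$, a contradiction.

Now let $s_V=0$, so that $I_n(0,\chi)$ is unitary and semisimple. By Lemma \ref{L:FJ}, a maximal $T$ for any constituent has $Z_{n-k}=1$. For such $T$, the spaces $J_TR_n(V')$, with $\dim V'=d$ and $\chi_{V'}=\chi$, span $J_TI_n(0,\chi)$. Indeed, if $\ep=1$ we can take $V'=T\oplus\langle c\rangle$. If $\ep=-1$, then $J_TI_n(0,1)=1\oplus\det$, and we take the two twists of $T$. So $I_n(0,\chi)=\sum R_n(V')$, and the assertion follows.
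\end{proof}

\section{On the local theta lift}

In this section $F$ is any local field of characteristic not $2$, and $\pi$ is an irreducible unitary representation of $G$.

\begin{lemma}\label{L:cons}
If $\pi$ lifts to spaces $V$ and $V'$ of the same character with $\dim V+\dim V'\leq2d$, then they are in the same tower.
\end{lemma}
\begin{proof}
In characteristic $0$, and in particular for archimedean $F$, this is part of the conservation relations \cite{Ra,KR4,SZ}. Here is a proof for every non-archimedean $F$.

Adding hyperbolic planes, we may assume $\dim V+\dim V'=2d$. If the towers differ, then $V^\sharp=V\oplus(-V')$ equals $V_0\oplus\HH^{n-1}$. Here $V_0$ is anisotropic of dimension $4$ if $\ep=1$, and is the zero space with $\eta=\det$ if $\ep=-1$. Since $\omega_{V^\sharp,W}$ maps onto $\pi\otimes\overline\pi$, its space $\Omega$ of $G$-coinvariants is non-zero. We show that $\Omega=0$ for all $W$, by induction on $n$.

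The case $n=1$ is clear. Let $n\geq2$, write $V^\sharp=V^\flat\oplus\HH$, and use the mixed model $\Sw(W,\omega_{V^\flat,W})$.

We first claim that the commutator subgroup $H^+$ of $H(V^\sharp)$ acts trivially on $\Omega$. Suppose $\ep=1$ and $n=2$. The only $Z_1$-invariant functionals on $\omega_{V_0,W}$ are the multiples of evaluation at $0$, which is not $G$-invariant. Considering the two $G$-orbits in $W$, we get $\dim\Omega\leq1$, whence the claim. In the other cases, the analogue of $Z_{n-1}$ in $H(V^\sharp)$ is non-trivial, and its conjugates generate $H^+$. Argue as in Lemma \ref{L:FJ}(b), with the two groups interchanged. For $\dim T=k$ with $1\leq k\leq n-1$, the space $J_T\Omega$ is either zero or the space $\Omega$ attached to $T^\perp\subset W$ and $V_0\oplus\HH^{n-1-k}$. It vanishes by induction, and the claim follows.

Let $\lambda\neq0$ be a functional on $\Omega$. The torus of $\HH$ acts by $\m(t)\phi(w)=|t|^{n/2}\phi(tw)$, up to a unitary character. If $\lambda$ factors through $\phi\mapsto\phi(0)$, then $\m(t)$ scales it by a factor of modulus $|t|^{n/2}$.

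Otherwise, restrict $\lambda$ to the $\phi$ vanishing at $0$. Being invariant under $G$ and under unipotent elements of $H^+$, this restriction has the form
\[
 \phi\longmapsto\int_{G_w\backslash G}\lambda_0\big((\omega(g)\phi)(w)\big)\,dg,
\]
where $w\neq0$ is isotropic, and $\lambda_0$ is invariant under the subgroup $V^\flat\otimes w$ of the Heisenberg group. The Levi element of $G$ multiplying $w$ by $t$ scales $\lambda_0$ by a factor of modulus $|t|^{\dim V^\flat/2}=|t|^{d-1}$. The invariant measure on the isotropic cone is homogeneous of degree $d-1$. These factors cancel, and we find the modulus $|t|^{n/2}$ again. Both cases contradict $\m(t^2)\in H^+$.
\end{proof}

\begin{thm}\label{T:local}
If $m\geq d$ and $\pi$ lifts to $V$, then $\cZ^*$ is non-zero on $R_n(V)\otimes\overline\pi\otimes\pi$.
\end{thm}
\begin{proof}
If not, there is a non-zero $G$-map $\lambda:I_n(s_V,\chi)\to\pi$ vanishing on $R_n(V)$.

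For non-archimedean $F$, the map $\lambda$ induces a non-zero map on some constituent of the quotient. This contradicts Proposition \ref{P:quot} and Lemma \ref{L:cons}. This argument, which is that of \cite{GQT}, also covers two archimedean cases. If $F=\C$ and $\ep=1$, the quotient is zero. If $\ep=-1$, it is $R_n(V')$ with $\dim V'=2d-m$ and the opposite sign character, or zero if $m>2d$. (See \cite{LZ2}, \cite[\S5]{GQT} and \cite[\S7]{SZ}.)

There remains the case $F=\R$, $\ep=1$, for which we adapt Howe's degree argument \cite{H}. Let $n=2\ell$, let $V$ have signature $(p,q)$, and put $t=(p-q)/2$. We use the following facts from \cite{KR1,LZ1}. The module $I_n(s_V,\chi)$ is multiplicity free under the cover of $\mathrm U(n)$. It is the sum of the $R_n(p',q')$ with $p'+q'=m$ and $p'\equiv p\bmod2$. For any signature $(p,q)$, the module $R_n(p,q)$ is generated by the $K$-type $\det^t$, and contains the $K$-types $\det^t\otimes(2^j,0^{n-j})$ for $j\leq\min(p,n)$.

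Choose $p'$ nearest to $p$ such that $\lambda$ is non-zero on $R_n(p',q')$. By symmetry assume $p'\geq p+2$, and put $t'=t+p'-p$. Then $\lambda$ gives a non-zero map on
\[
 Y=R_n(p',q')\big/\big(R_n(p',q')\cap R_n(p'-2,q'+2)\big).
\]
Since the generator $y$ of type $\det^{t'}$ survives, $e:=n+1-p'$ is non-negative. Let $\mathfrak P^\pm$ and $\mathfrak p^\pm\subset\mathfrak P^\pm$ be the usual abelian subalgebras for $G_n$ and $G$. The minors of size $e+1$ in $S(\mathfrak P^-)$ send $y$ into the $K$-type $\det^{t'-2}\otimes(2^{p'-2},0^{e+1})$, which is zero in $Y$. Filter $Y$ by applying the standard filtration of the enveloping algebra to $y$. By classical invariant theory, $\operatorname{gr}Y$ is a quotient of
\[
 {\det}^{t'}\otimes S(\mathfrak P^+)\otimes S(\C^e\otimes\C^{n*})^{\OO(e)}.
\]
The Fock model of $\overline\omega_{V,W}$, graded by degree, is
\[
 {\det}^{-t}\otimes S(\C^q\otimes\C^\ell)\otimes S(\C^p\otimes\C^{\ell*}).
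\]

Now $Y\otimes\overline\omega_{V,W}$ maps onto $\pi\otimes\overline\pi$, so it has a non-zero invariant functional. Give $\mathfrak P^\pm$ degree $2$, and restrict the functional to the first filtration step on which it is non-zero. We get a non-zero $\mathrm U(\ell)$-invariant functional on the graded module which kills the image of $\mathfrak p^-$.

The $\OO(e)$-invariants form a direct summand, and $\mathfrak p^-$ acts through the $\OO(e+p)$-invariant quadrics in $S(\C^{e+p}\otimes\C^{\ell*})$. By \cite{KV}, the quotient by these quadrics contains only duals of representations whose Young diagrams have at most $e+p$ boxes in the first two columns. All the remaining symmetric algebras are polynomial representations of $\mathrm U(\ell)$. So one of these diagrams occurs in $\det^{t'-t}$ times a polynomial representation. As $t'-t\geq2$, its first two columns are full. Thus $n\leq e+p\leq n-1$, which is absurd.
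\end{proof}

\section{On the regularized theta integral}

From now on $F$ is global. Fix $m\geq0$ and $\chi$, and put $s_N=\rho_N-m/2$, so that $s_n=-s_V$. We call $N$ \emph{large} if $N>n$ and $N\geq2m+4$.

\subsection{Regularization}
Write $V=V_0\oplus\HH^r$ with $V_0$ anisotropic. Let $x_1,\dots,x_r$ be the standard isotropic vectors, and let $V_1$ be the complement of the first plane. By reduction theory, $[H]$ is covered by the elements $bh_0$, where $h_0$ lies in a compact set and $b=(b_1,\dots,b_r)$ lies in the split torus with $|b_1|\geq\dots\geq|b_r|\geq1$. The measure is bounded by a multiple of $\delta(b)^{-1}db$, where
\[
 \delta(b)=\prod_j|b_j|^{m+1-\ep-2j}.
\]
All estimates below are uniform for $h_0$ in compact sets, and $B$ denotes an arbitrarily large number.

Let $r>0$. For $\phi_0\in\Sw(V(\A)^a)$ and an idele $t$ with $|t|\geq1$, put
\[
 \Psi_t(h)=\sum_{x\in V(F)^a}\phi_0(th^{-1}x),\qquad
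 \Psi^0_t(h)=\sum_{x\in V_1(F)^a}\int_{\A^a}\phi_0(th^{-1}(yx_1+x))\,dy.
\]
Then, uniformly in $t$,
\begin{equation}\label{E:poisson}
 (\Psi_t-\Psi_t^0)(bh_0)\ll\min(1,|b_1/t|^{-B}),\qquad \Psi^0_t(bh_0)\ll|b_1|^{ar}.
\end{equation}
Indeed, the $x_j$-coordinates are scaled by $t/b_j$, the dual coordinates by $tb_j$, and the others by $t$. If $|b_1|\leq|t|$, both functions are therefore bounded. If $|b_1|\geq|t|$, apply Poisson summation in the $x_1$-coordinate. The non-zero frequencies, and the terms whose coordinate dual to $x_1$ is non-zero, decrease rapidly in $|b_1/t|$. The other sums cost only a fixed power of $|b_1/t|$.

Let $N$ be large, and let $u$ be a finite place at which all the data are unramified. Put $c=N-\frac12(m-1-\ep)$. Let $z$ be the element of the spherical Hecke algebra of $H(F_u)$ which has total mass $1$ and Satake transform proportional to
\[
 \prod_i\big(X_i+X_i^{-1}-q_u^{c}-q_u^{-c}\big).
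\]
This normalization is possible because the exponents of the trivial representation are smaller than $c$ in absolute value. By the Satake isomorphism,
\begin{equation}\label{E:kill}
\parbox{0.85\textwidth}{$z$ kills every function on $H(\A)$ which is spherical at $u$, left invariant under the unipotent radical of the stabilizer of $Fx_1$, and transforms under $b_1$ by $|b_1|^N$.}
\end{equation}
If $r=0$, put $z=1$. By \eqref{E:poisson} with $a=N$ and $t=1$, the function $\theta(\omega(z)\phi)(g,h)$ decreases rapidly in $h$, with bounds of moderate growth in $g$. We set
\[
 \cI_V(\phi)(g)=\int_{[H]}\theta(\omega(z)\phi)(g,h)\,dh,\qquad\phi\in\omega_{V,N}.
\]
Applying the operators for two places in succession shows that $\cI_V$ is independent of $u$. Hence it is $G_N(\A)$-equivariant and $H(\A)$-invariant.

\subsection{The Siegel-Weil formula in large rank}
Let $\cE_N$ be the space of residues of the $E_N(s,\Phi)$ at $s_N$ if $s_N>0$, and the space of their values at $0$ if $s_N=0$.

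\begin{prop}\label{P:SW}
For large $N$, the poles of $E_N(s,\Phi)$ at $s_N$ are at most simple, and $\cE_N=\sum_V\cI_V(\omega_{V,N})$, where $V$ runs over the spaces of dimension $m$ and character $\chi$.
\end{prop}
\begin{proof}
Over number fields, this is the known description of the residues together with the first term identity \cite{KR3,Ic,Mo,JS}; see also \cite[\S\S6--7]{GQT}. So let $F$ be a function field. By the $T$-coefficient of a form we mean its Fourier coefficient for $(Z_{\dim T},\psi_T)$.

\emph{Step 1.} Let $\mathcal A\neq0$ be a $G_N(\A)$-stable space of automorphic forms which, at some place $u$, is a sum of quotients of $I_N(s_N,\chi_u)$. We claim that some $T$-coefficient with $\dim T=m$ is non-zero on $\mathcal A$.

Choose $T$ of maximal dimension $k$ with a non-zero coefficient. It suffices to show $k\geq m$, since we can then restrict $T$ to a subspace. Suppose $k<m$. On $(G_{N-k}\ltimes U_k)(\A)$, the $T$-coefficients are finite sums $\sum_i\theta_T(\phi_i)F_i$, with $F_i$ automorphic on $G_{N-k}$. By maximality, the $F_i$ are left invariant under $Z_{N-k}(\A)$, and so under its rational conjugates. At $u$ these generate a normal subgroup, which therefore acts trivially on the $F_i$. By Lemma \ref{L:FJ}(a) and (c), $s_N=\rho_{N-k}$. This means $k=m$, a contradiction.

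\emph{Step 2.} Let $\dim T=m$. As in Lemma \ref{L:FJ}(a), only the open $Q_m$-orbit contributes to the $T$-coefficient of $E_N(s,\Phi)$. Let $w$ be the long Weyl element of $G_m$. The integral
\[
 \mathcal W_T(g)=\int_{Z_m(\A)}\Phi(wxg)\overline{\psi_T(x)}\,dx
\]
converges absolutely for $\operatorname{Re}s+\frac12(N-m)>\rho_m$, and in particular near $s_N$. By the Stone-von Neumann theorem, for $y\in U_m(\A)$ and $g\in G_{N-m}(\A)$ it is a finite sum
\[
 \mathcal W_T(yg)=\sum_i(\omega_T(yg)\phi_i)(0)\,\Phi_i(g),
\]
with sections $\Phi_i$ of $I_{N-m}(s,\chi\chi_T^{-1})$ holomorphic near $s_N$. The map $\Phi\mapsto\sum\phi_i\otimes\Phi_i$ is surjective, being an absolutely convergent Euler product of the local surjections of Lemma \ref{L:FJ}(a). Summing over the orbit, we find that the $T$-coefficient is
\[
 \sum_i\theta_T(\phi_i)(yg)\,E_{N-m}(s,\Phi_i)(g).
\]
Now $s_N=\rho_{N-m}$ is the edge of convergence for $E_{N-m}$. There it has at most a simple pole, and none unless $\chi_T=\chi$. In that case the residue is a fixed non-zero multiple of $\sum_\eta(\int_K\Phi_i\eta)\,\eta$, summed over the global sign characters.

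Let $\Phi$ vary at one place $u$. The order of the pole of $E_N$ stays bounded, since $I_N(s_N,\chi_u)$ is finitely generated, and the leading coefficient is equivariant at $u$. If the order exceeded $1$, this coefficient would contradict Step 1. So the pole is at most simple.

\emph{Step 3.} Locally, the integral $\int_H\langle\omega(h)\phi,\phi'\rangle\,dh$ converges for $N>m$ by the Cartan decomposition, and is non-zero for $\phi=\phi'\geq0$. By Lemma \ref{L:const}, it identifies $R_N(V)$ with the contragredient of $R_N(-V)\subset I_N(-s_N,\chi^{-1})$. Dualizing and taking tensor products, we get global surjections $p_V:I_N(s_N,\chi)\to R_N(V)$. Only one local constituent can be spherical, so each $\Phi$ is killed by almost all $p_V$. The targets are irreducible and inequivalent, so $\bigoplus p_V$ is surjective.

The map $\cI_V$ factors through $R_N(V)$. For $\dim T=m$, the $T$-coefficient of $\cI_V(\phi)$ is zero unless $T\cong V$. In that case, the $x\in V(F)^m$ with Gram matrix $T$ form a free $H(F)$-orbit, and the coefficient unfolds to the theta series of
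\[
 \int_{H(\A)}(\omega(h)\phi)(x,\cdot)\,dh\in\omega_{V,N-m}.
\]
This is not identically zero. By Lemma \ref{L:FJ}, the $(G_{N-m}\ltimes U_m)(\A)$-maps $I_N(s_N,\chi)\to\omega_{V,N-m}$ form a line. Comparing with Step 2, we find constants $c_V\neq0$ such that
\[
 \operatorname{Res}_{s=s_N}E_N(s,\Phi)-\sum_Vc_V\,\cI_V(p_V\Phi)
\]
has no non-zero $T$-coefficient with $\dim T=m$, for every $\Phi$. It vanishes by Step 1.
\end{proof}

\subsection{Descent}
For an automorphic form $\mathcal F$ on $G_N$, define a form $D\mathcal F$ on $G_{N-1}$ as follows. Take the constant term along $Q_1$, project to the generalized eigenspace of $\GL(1,\A)$ for $\chi|t|^{m/2}$, and restrict to $G_{N-1}$.

Since $Q_1$ has two orbits on the Lagrangians, for $t\in\GL(1,\A)$ and $g\in G_{N-1}(\A)$ we have
\begin{multline}\label{E:ct}
 E_N(s,\Phi)_{Q_1}(tg)=\chi(t)|t|^{\rho_N+s}E_{N-1}(s+\tfrac12,\Phi)(g)\\
 +\chi(t)|t|^{\rho_N-s}E_{N-1}(s-\tfrac12,M_1(s)\Phi)(g).
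\end{multline}
Here $M_1(s)$ is the intertwining integral of the open orbit, and sections are tacitly restricted to the smaller group.

\begin{prop}\label{P:descent}
If $N\geq n$ and $s_N>0$, the poles of $E_N$ at $s_N$ are at most simple. If moreover $N>n$, then $D\cE_N=\cE_{N-1}$.
\end{prop}
\begin{proof}
We use downward induction, starting from Proposition \ref{P:SW}. Let $N>n$ and $s_N>0$, and assume that the poles of $E_N$ are at most simple. The two characters in \eqref{E:ct} are distinct at $s_N$, and the second is $\chi|t|^{m/2}$. So $E_{N-1}(s-\frac12,M_1(s)\Phi)$ has at most a simple pole, with residue $D\operatorname{Res}E_N(s,\Phi)$.

Locally, $M_1(s)$ is a product of rank one integrals with parameters $2s,\dots,2s+N-2$ and, if $\ep=1$, also $s+\frac{N-1}2$. So it converges for $\operatorname{Re}s>0$. Sections supported on the open orbit show that it maps onto $I_{N-1}(s-\frac12,\chi_v)$. By the Gindikin-Karpelevich formula, the unramified places contribute $\zeta^S(2s)/\zeta^S(2s+N-1)$ times
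\[
 1,\qquad \frac{L^S(s+\frac{N-1}2,\chi)}{L^S(s+\frac{N+1}2,\chi)},\qquad\text{or}\qquad\frac{\zeta^S(2s+N-1)}{\zeta^S(2s+N)}
\]
in the orthogonal, symplectic and metaplectic cases respectively. We have $N\geq2$, and $N\geq3$ if $\ep=1$. Hence all the factors except $\zeta^S(2s)$ are finite and non-zero for $s\geq\frac12$.

Thus, near $s_N$, we have a holomorphic family of surjections, namely $M_1(s)$ if $s_N>\frac12$, and $(s-\frac12)M_1(s)$ if $s_N=\frac12$. It has a holomorphic right inverse on any finite sum of $K$-isotypic components. Both assertions follow.
\end{proof}

To continue past $s_N=0$, put $N_0=m-\ep$ and suppose $N_0\geq1$. For $1\leq j\leq N_0$ we have
\begin{equation}\label{E:past}
 D^jE_{N_0}(0,\Phi)=\Big[E_{N_0-j}(\tfrac j2+s,\Phi)+E_{N_0-j}(\tfrac j2-s,M(s)\Phi)\Big]_{s=0},
\end{equation}
where $E_0(s,\Phi)=\Phi(1)$. For $j=1$, apply \eqref{E:ct} to both sides of the functional equation to identify its second term, and note that $\rho_{N_0}=m/2$. For the induction step, $\rho_{N_0-j}+j/2=m/2$. So on Laurent coefficients at $j/2>0$, the operator $D$ selects the first term of \eqref{E:ct}.

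\section{On the global theta lift}

We will use the following condition on $\pi$ and $V$.
\begin{itemize}
\item[$(*)$] Either $\Theta_V(\pi)=0$, or the first non-zero lift in the tower of $V$ occurs in dimension $m-2e$, with $e=0$ or $e<2s_V$.
\end{itemize}
The square-integrability in the next proposition goes back to \cite{Mo}.

\begin{prop}\label{P:limit}
Assume $(*)$. Then the functions $\vartheta_i=\theta(\phi_i,f_i)$, $i=1,2$, are square-integrable. Let $N=n+a$ be large, and let $\phi=\phi_0\otimes\phi_1\otimes\overline{\phi}_2$ with $\phi_0\in\Sw(V(\A)^a)$. Then
\[
 \int_{[G\times G]}D^a\cI_V(\phi)(\iota(g_1,g_2))\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2=\phi_0(0)\langle\vartheta_1,\vartheta_2\rangle.
\]
This holds also for $W=0$, where the $\vartheta_i$ are constants and $e=r$.
\end{prop}
\begin{proof}
Consider
\[
 C(t)=\chi(t^a)^{-1}|t|^{-am/2}\int_{[G\times G]}\cI_V(\phi)(\m(t1_a)\iota(g_1,g_2))\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2.
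\]
By Fubini's theorem,
\[
 C(t)=\int_{[H]}z*(\Psi_t\vartheta_1\overline\vartheta_2)(h)\,dh.
\]
We claim that $C(t)\to\phi_0(0)\langle\vartheta_1,\vartheta_2\rangle$ as $|t|\to\infty$. Now $\Psi_t\to\phi_0(0)$ uniformly on compact sets, and $z$ has mass $1$. So the claim is clear if $r=0$ or $\Theta_V(\pi)=0$. In the other cases we need an integrable majorant.

In the mixed model $\Sw(W^r)\otimes\omega_{V_0,W}$, the theta kernel at $(g,bh_0)$ is, up to a factor of modulus $1$,
\[
 \prod_j|b_j|^{n/2}\sum_{w\in W(F)^r}\theta_{V_0}\big((\omega(g,h_0)\phi_i)(b_1w_1,\dots,b_rw_r)\big).
\]
Integrate this against $\overline f_i$. The terms whose first non-zero entry is $w_k$ contribute
\[
 O\Big(|b_k|^{-B}\prod_{j<k}|b_j|^{n/2}\Big),
\]
because $|b_j|\leq|b_k|$ for $j\geq k$. The terms with $w_1=\dots=w_{e+1}=0$ give a theta lift below the first occurrence, which is zero. Hence, setting $b_{r+1}=1$,
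\[
 |\vartheta_i(bh_0)|^2\ll\Xi(b):=|b_{e+1}|^{-B}\prod_{j\leq e}|b_j|^n.
\]
In $\Xi\delta^{-1}$, the exponent of $|b_k/b_{k+1}|$ is $k(k-2s_V)<0$ for $1\leq k\leq e$. It is also negative for $k>e$ if $B$ is large. Thus $\Xi\delta^{-1}$ is integrable, and $\vartheta_i$ is square-integrable.

Let $\vartheta_i^0$ be the contribution of the terms with $w_1=0$. The same estimate gives $\vartheta_i-\vartheta_i^0\ll|b_1|^{-B}$. By \eqref{E:poisson}, uniformly in $|t|\geq1$,
\begin{align*}
 \Psi_t\vartheta_1\overline\vartheta_2-\Psi_t^0\vartheta^0_1\overline{\vartheta^0_2}
 &=(\Psi_t-\Psi^0_t)\vartheta_1\overline\vartheta_2+\Psi_t^0\big(\vartheta_1\overline\vartheta_2-\vartheta^0_1\overline{\vartheta^0_2}\big)\\
 &\ll\Xi(b)+|b_1|^{-B}.
\end{align*}
The subtracted term transforms under $b_1$ by $|b_1|^{a+n}=|b_1|^N$, so $z$ kills it by \eqref{E:kill}. The claim now follows by dominated convergence.

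In $C(t)$ we may replace $\cI_V(\phi)$ by its constant term along $Q_a$. Indeed, the difference decreases rapidly in $t$, with moderate growth in $g_1,g_2$ \cite[\S I.2]{MW}. After this replacement $C$ is a finite function on $F^\times\backslash\A^\times$. Since it has a limit, its generalized eigencomponent for the trivial character equals that limit.

Apply this to all the functions $\phi_0(xA)$, $A\in\GL(a,\A)$, which have the same value at $0$. We see that, after pairing with $\overline f_1\otimes f_2$, the component of the constant term with the central character of $\chi|\det|^{m/2}$ is
\[
 A\longmapsto\chi(\det A)|\det A|^{m/2}\phi_0(0)\langle\vartheta_1,\vartheta_2\rangle.
\]
The operator $D^a$ discards the other components and evaluates this one at $A=1$.
\end{proof}

Over number fields, the following consequence is due to Yamana \cite{Y}.

\begin{cor}\label{C:pole}
Let $m<d$. If $L(s,\pi,\chi)$ has a pole at $\frac12(d-m+1)$, then $\Theta_V(\pi)\neq0$ for some $V$ of dimension $m$ and character $\chi$. Conversely, if such a $V$ is the first occurrence in its tower, then there is a pole at this point.
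\end{cor}
\begin{proof}
By \eqref{E:ord}, there is a pole if and only if $\cE_n$ pairs non-trivially with $\overline\pi\otimes\pi$. This cannot happen for $m<0$, when the Eisenstein series converges. For $m\geq0$, Propositions \ref{P:SW} and \ref{P:descent} give $\cE_n=\sum_VD^a\cI_V(\omega_{V,n+a})$. Now apply Proposition \ref{P:limit}, first to the case where all the lifts vanish, and then to the case $e=0$.
\end{proof}

The next theorem was known over number fields for cuspidal lifts \cite{GQT,Y} and in the convergent range \cite{Li1}.

\begin{thm}\label{T:inner}
Assume that $m\geq d$, that $(*)$ holds, and that every $\pi_v$ lifts to $V_v$. Then all the integrals $\cZ$ are holomorphic at $s_V$, and
\[
 \langle\theta(\phi_1,f_1),\theta(\phi_2,f_2)\rangle=c\,\vol([H])\,\cZ(s_V,\Phi_{\phi_1\otimes\overline\phi_2},f_1,f_2),
\]
where $c=1$ if $m>d$ and $c=\frac12$ if $m=d$.
\end{thm}
\begin{proof}
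Holomorphy is clear if $s_V=0$. A pole at $s_V>0$ would give, by Corollary \ref{C:pole}, a non-zero lift to a space of dimension $2d-m$. By Lemma \ref{L:cons}, that space would lie in the tower of $V$. Then $e\geq2s_V>0$, contrary to $(*)$.

Put $N_0=m-\ep\geq n$, and let $N$ be large. By Propositions \ref{P:SW} and \ref{P:descent}, for $\phi\in\omega_{V,N}$ there is $\Phi'\in I_{N_0}(0,\chi)$ with
\[
 D^{N-N_0}\cI_V(\phi)=E_{N_0}(0,\Phi').
\]
By the functional equation, we may replace $\Phi'$ by $\frac12(\Phi'+M(0)\Phi')$. So assume $M(0)\Phi'=\Phi'$.

To identify $\Phi'$, apply $D^{N_0}$. By \eqref{E:past}, the right side becomes $2\Phi'(1)$. By Proposition \ref{P:limit} for $W=0$, the left side becomes $\vol([H])\phi(0)$. That proposition applies because $r<m-\ep$; note that $m\geq3$ if $\ep=1$. Translating by the maximal compact subgroup of $G_{N_0}(\A)$, we conclude that
\[
 \Phi'=\tfrac12\vol([H])\,\Phi_\phi|_{G_{N_0}}.
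\]

Now take $\phi=\phi_0\otimes\phi_1\otimes\overline\phi_2$ with $\phi_0(0)=1$. Apply $D^{N_0-n}$ instead, and pair with $\overline f_1\otimes f_2$. The left side gives the inner product, by Proposition \ref{P:limit}. If $N_0=n$, the right side gives $\cZ(0,\Phi',f_1,f_2)$. If $N_0>n$, each of the two terms of \eqref{E:past} gives $\cZ(s_V,\Phi'|_{G_n},f_1,f_2)$, by holomorphy and because $M(0)\Phi'=\Phi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
Suppose $\Theta_V(\pi)\neq0$. Then all the local lifts are non-zero. Let $m_1\leq m$ be the first occurrence in the tower. If $m_1<d$, then Corollary \ref{C:pole} gives (a). If $m_1\geq d$, then $e\leq s_V$, so $(*)$ holds. Theorem \ref{T:inner}, applied to the norm of a non-zero lift, gives (b).

Conversely, assume that all the local lifts are non-zero. Suppose first that (b) holds but $\Theta_V(\pi)=0$. Then $(*)$ holds, and Theorem \ref{T:inner} shows that $\cZ(s_V)$ is holomorphic and vanishes on $R_n(V)$. By (b), the order in \eqref{E:ord} is then $0$. So, for large $S$, the value $\cZ(s_V)$ is a non-zero multiple of $\prod_{v\in S}\cZ_v^*$. This contradicts Theorem \ref{T:local}.

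Next suppose that (a) holds. By Corollary \ref{C:pole}, $\pi$ has a non-zero lift to a space $V'$ of character $\chi$ and dimension $m'$, with $m'\leq m$ and $m'<d$. We may take $V'$ to be the first occurrence in its tower. If $m+m'\leq2d$, then $V$ lies in this tower by Lemma \ref{L:cons}, and we are done. Otherwise $m>d$, and the space of dimension $m$ in the tower of $V'$ satisfies $(*)$ and carries a non-zero lift. Theorem \ref{T:inner} for that space gives (b), and the previous case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
By the tower property, $\pi$ has a non-zero lift to some space with the same dimension and character as $V$. So (a) or (b) holds, and Theorem \ref{T:main1} applies to $V$. For the last assertion, note that the anisotropic dimension of a global tower is the maximum of the local ones.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
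By \eqref{E:ord}, the order of $L$ at $1$ is at most that of $L^S$. So the first assertion follows from Theorem \ref{T:main1}. A pole at $1$ gives a non-zero lift to a space $V'$ of dimension $d-1$, and $V'$ lies in the tower of $V$ by Lemma \ref{L:cons}.
\end{proof}

\section{On the theta lift from $\Sp(2\ell)$}

\begin{proof}[Proof of Theorem \ref{T:main3}]
(1) By \cite[Theorem 1.5.2]{A}, there are self-dual cuspidal representations $\tau_i$ of $\GL(n_i,\A)$ and integers $b_i\geq1$, with $\sum n_ib_i=2\ell+1$ and $b_i$ odd when $n_i=1$, such that for every quadratic character $\chi$
\[
 L^S(s,\pi,\chi)=\prod_i\prod_{j=0}^{b_i-1}L^S\Big(s-\frac{b_i-1}2+j,\tau_i\otimes\chi\Big).
\]
Let $b=\max b_i$. By \cite{JaS}, this function has no zero at real $s\geq(b+1)/2$.

Suppose $b>\ell$. Then $b$ is odd and is attained only once, by a quadratic character $\tau_1$. So $L^S(s,\pi,\tau_1)$ has a pole at $(b+1)/2$. By Corollary \ref{C:pole}, $\pi$ lifts to a space $V'$ of dimension $2\ell+1-b$. Now $\pi$ has a non-zero $T$-coefficient with $\dim T=\ell$, since non-zero cusp forms are non-singular \cite{Li2}. At a finite place $\pi_v$ is a quotient of $\omega_{V'_v,\ell}$, so $T$ embeds in $V'_v$. Hence $b=\ell+1$, and $\ell$ is even.

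In all cases $(b+1)/2\leq\lfloor\ell/2\rfloor+1$. For even $m>3\ell$ we have $s_V+\frac12=\frac m2-\ell\geq\lfloor\ell/2\rfloor+1$. So condition (b) of Theorem \ref{T:main1} holds.

(2) Let $\tau$ come from an elliptic cuspidal eigenform of level one and large weight $2k$, with $k\equiv\ell/2\bmod2$. Its Ikeda lift \cite{Ik2} gives a cuspidal representation $\pi$ of $\Sp(2\ell,\A)$. It is unramified at all finite places, and $\pi_\infty$ is the holomorphic discrete series of scalar weight $k+\ell/2$.

Choose a quadratic character $\chi\neq1$ with $\chi_\infty(-1)=-(-1)^{\ell/2}$. The finite part of $L(s,\pi,\chi)$ is the entire function
\[
 L(s,\chi)\prod_{i=1}^{\ell}L\Big(s+\frac{\ell+1}2-i,\tau\otimes\chi\Big).
\]
The archimedean factor is holomorphic for $s>0$, since $\pi_\infty$ is tempered. The root number of $\tau\otimes\chi$ is $(-1)^k\chi_\infty(-1)=-1$, so $L(\ell/2,\pi,\chi)=0$. By Theorem \ref{T:main1}, $\Theta_V(\pi)=0$ for every $V$ of dimension $3\ell$ and character $\chi$.

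It remains to find such a $V$ with no local obstruction. As $3\ell-2\geq2\ell$ and $k$ is large, $\pi_\infty$ lifts to a definite space of dimension $3\ell-2$ \cite{KV}. Adding $\HH$ gives a space $V_\infty$ of character $\chi_\infty$.

At a finite place, the first occurrences in the two towers of character $\chi_v$ add up to $4\ell+4$ \cite{SZ}. Since $3\ell\geq2\ell+2$, the representation $\pi_v$ lifts to some $V_v$ of dimension $3\ell$. For almost all $v$ we can take the unramified space, because $\cZ_v^*$ is non-zero on the spherical section.

Finally, let $v_0$ be a finite place where $\chi$ ramifies. If $\pi_{v_0}$ lifted to a space of character $\chi_{v_0}$ and dimension at most $2\ell$, its cuspidal support would contain an unramified twist of $\chi_{v_0}$ \cite{Kd}. This is impossible, so both first occurrences at $v_0$ equal $2\ell+2$. We may therefore choose the Hasse invariant of $V_{v_0}$ so that the $V_v$ come from a global space.
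\end{proof}

\end{document}
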